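\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\En}{\mathsf{E}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\mom}[1]{\langle #1\rangle}

\begin{document}

\title[Past the first shock]{Past the First Shock for the $3D$ Compressible Euler Equations: Global Continuation and Immediate Loss of Uniqueness for an Open Set of Smooth Data}
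\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the compressible Euler equations for an ideal gas on a torus of dimension $d\geq2$, with adiabatic exponent $1<\gamma\leq1+2/d$. We prove that a smooth solution that forms a shock can be continued past its first singularity, for all time, as an entropy solution. There are infinitely many continuations and they separate immediately, so the first singular time is exactly the time at which uniqueness is lost. We assume no symmetry, allow vorticity and dynamic entropy, and impose no non-degeneracy condition on the singular set. The hypotheses are that derivatives tangent to one family of acoustic characteristics stay bounded and that no large jump forms at the first instant. By the shock formation theorem of Luk and Speck, they hold for an open set of smooth data in three dimensions.

The continuations conserve mass, momentum and energy locally and satisfy the local entropy inequality. Their density and entropy are bounded. Their velocity lies in $L^3$ and is locally bounded away from the first singular time. The main new step is to extend the solution in geometric coordinates until it folds over physical space, and to show that the alternating sum of its sheets is a subsolution with a positive definite Reynolds stress.
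\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and summary of main results}\label{S:INTRO}

Our main result is Theorem~\ref{T:MAIN}. It describes what happens to the Cauchy problem for the compressible Euler equations when a smooth solution forms its first shock. Until that moment, the smooth solution is the only entropy solution. Afterwards, entropy solutions continue to exist for all time, and they are not unique on any time interval. Our second result, Theorem~\ref{T:OPEN}, shows that this occurs for an open set of smooth data in three dimensions.

The starting point is the work of Speck \cite{Sp}. He reformulated the equations with dynamic entropy in order to prove shock formation without symmetry, a program that he completed with Luk \cite{LS}. He also pointed to the problem that lies behind it: to continue the solution past the singularity as a weak solution of the full system. We show that the estimates of \cite{LS}, which stop at the first singular time, suffice to construct such continuations.

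\subsection{Paper outline}
The rest of Sect.~\ref{S:INTRO} contains background and context. In Sect.~\ref{S:GEOMETRY}, we define shock singularities and derive their basic properties. In Sect.~\ref{S:RESULTS}, we state the two theorems and deduce the second from the first. Sect.~\ref{S:OVERVIEW} is an overview of the proof of Theorem~\ref{T:MAIN}, which we give in Sect.~\ref{S:PROOF}.

\subsection{Notation}
Space is a torus $\T=\prod_{i=1}^d\R/L_i\mathbb{Z}$ with $d\geq2$, and integrals over it are normalized so that $\int_\T1=1$. We write $x=(x^1,x')$. The indices $a,b$ run over $2,\dots,d$, and repeated indices are summed. Inequalities between symmetric matrices refer to quadratic forms. For a vector field $g$ of mean zero on a flat torus, we set
\[
\RR g:=\nabla u+(\nabla u)^T-(\Div u)\Id,\qquad u:=\Delta^{-1}g .
\]
Then $\RR g$ is symmetric and $\Div\RR g=g$. Both $\RR$ and $\nabla\Delta^{-1}$ are convolutions with integrable kernels.

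\subsection{Basic background on entropy solutions}
The unknowns are the density $\varrho$, the velocity $v$ and the specific entropy $s$. The pressure and the energy density are
\[
p=\varrho^\gamma e^s,\qquad E=\frac12\varrho|v|^2+\frac{p}{\gamma-1},\qquad 1<\gamma\leq1+\frac2d .
\]
For $d=3$, this is the whole physical range $1<\gamma\leq5/3$. The equations and the entropy inequality are
\begin{subequations}\label{E:EULER}
\begin{align}
\partial_t\varrho+\Div(\varrho v)&=0,\\
\partial_t(\varrho v)+\Div(\varrho v\otimes v)+\nabla p&=0,\\
\partial_tE+\Div\big((E+p)v\big)&=0,\\
\partial_t(\varrho s)+\Div(\varrho sv)&\geq0 .
\end{align}
\end{subequations}

\begin{definition}[\textbf{Entropy solution}]\label{D:ENTROPY}
An entropy solution is a triple $(\varrho,v,s)$ with $\varrho>0$ such that $\varrho,\varrho^{-1},s\in L^\infty$ and $v\in L^3$ on $[0,T]\times\T$ for every $T$ in its interval of existence, and such that \eqref{E:EULER} holds in the sense of distributions with the prescribed initial data.
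\end{definition}

We will use the variables $W:=(\varrho,m,S):=(\varrho,\varrho v,\varrho s)$ and the fluxes
\[
\Pi(W):=\frac{m\otimes m}{\varrho}+p(W)\Id,\qquad q(W):=\frac{Sm}{\varrho}.
\]
The restriction on $\gamma$ enters through the identity
\begin{equation}\label{E:KAPPA}
E(W)=\frac12\tr\Pi(W)+\kappa\,p(W),\qquad\kappa:=\frac1{\gamma-1}-\frac d2\geq0 .
\end{equation}
Galilean boosts, rotations, and the changes of units $(\varrho,v,p)\mapsto(\lambda\varrho,\mu v,\lambda\mu^2p)$ act linearly on $W$. A change of units shifts $s$ by a constant.

\subsection{A brief summary of the main results}
\begin{quote}
For an open set of smooth data in three dimensions, with vorticity and non-constant entropy allowed, there are infinitely many global entropy solutions. All entropy solutions agree up to the first singular time $T_*$. Any two of those that we construct differ on $(T_*,T_*+\tau)$ for every $\tau>0$.
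\end{quote}

\subsection{Context for the main results}
The geometric theory of shock formation without symmetry is due to Alinhac \cite{Al} and Christodoulou \cite{Ch1}. Vorticity and entropy were included in three dimensions by Luk--Speck \cite{LS} and by Buckmaster--Shkoller--Vicol \cite{BSV}. Portions of the boundary of the maximal classical development were constructed by Abbrescia--Speck \cite{AS1,AS2} and Shkoller--Vicol \cite{SV}. All of these works concern classical solutions.

Continuations with a shock front have been constructed in spherical symmetry \cite{Yi,CL} and in azimuthal symmetry \cite{BDSV}. Without symmetry, Christodoulou \cite{Ch2} solved a restricted problem in which the jumps of entropy and vorticity are neglected. These results are local in time and require a non-degenerate first singularity.

Non-uniqueness of entropy solutions in several dimensions was discovered by De Lellis--Sz\'ekelyhidi \cite{DS2}, for discontinuous data. Chiodaroli--De Lellis--Kreml \cite{CDK} found a Lipschitz datum with this property for the isentropic system. The closest predecessor of our result is the $C^\infty$ example of Chiodaroli--Kreml--M\'acha--Schwarzacher \cite{CKMS}. Both examples are plane symmetric compression waves, designed so that they focus into a finite jump at a single instant. A typical smooth solution does not behave in this way: it is still continuous at its first singular time.

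Data with many solutions are also known to be dense in Lebesgue-space topologies. This was shown by Chen--Vasseur--Yu \cite{CVY} for the isentropic system with a total energy inequality, by Boutros--Markfelder \cite{BM} with the local energy inequality, and by Chiodaroli--Feireisl \cite{CF} for the full system, locally in time. For incompressible flow, every $L^2$ datum has a global energy-admissible solution \cite{Inc}. The survey \cite{Fe} discusses the existence problem for \eqref{E:EULER}.

To our knowledge, Theorem~\ref{T:OPEN} gives the first open set of smooth data, in a class with weak--strong uniqueness, for which entropy solutions are not unique. It also appears to be the first published continuation, as entropy solutions of the full system, of an open set of shock-forming solutions without symmetry. Remark~\ref{R:LIMITS} records what we do not prove.

\section{Geometric background on shock singularities}\label{S:GEOMETRY}

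We describe a family of acoustic characteristics as graphs $x^1=X(t,y^1,x')$, labeled by $y^1$. Thus $y^1$ is an eikonal function and $(t,y)=(t,y^1,x')$ are the geometric coordinates of \cite{LS}. We set
\[
\Phi(t,y):=(X(t,y),y'),\qquad J:=\partial_1X,\qquad n:=(1,-X_2,\dots,X_d\cdot(-1)),
\]
so that $n=(1,-\nabla_{y'}X)$. Here $\partial_1=\partial/\partial y^1$, and the subscripts $t,a$ denote derivatives in the geometric coordinates. We call $\partial_t$ and $\partial_a$ \emph{tangential}. The Jacobian $J$ plays the role of the inverse foliation density. We write $U:=(p,v,s)$ and fix
\[
k:=2d+10,\qquad N:=2k+2 .
\]

\begin{definition}[\textbf{Shock singularity}]\label{D:SHOCK}
Consider a smooth solution on $[0,T_*)\times\T$, with $T_*<\infty$, such that $\varrho,\varrho^{-1},v,s$ are bounded and $\nabla_xU$ is unbounded. It has a \emph{shock singularity} at $T_*$ if there is a smooth function $X$ on $[0,T_*)\times\R^d$, with $X-y^1$ periodic and $J>0$, such that:
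\begin{enumerate}
\item the eikonal equation $X_t=v\cdot n+\sqrt{\gamma p/\varrho}\,|n|$ holds;
\item the tangential derivatives of order at most $N$ of $X-y^1$ and of $U\circ\Phi$ are bounded on $[0,T_*)\times\T$.
\end{enumerate}
Its \emph{strength} is $\limsup\varrho(t,x)/\varrho(t,\tilde x)-1$, taken as $t\uparrow T_*$ and $|x-\tilde x|\to0$.
\end{definition}

The strength is zero if the density is continuous up to $T_*$. The basic example is a simple plane wave, for which $U\circ\Phi$ depends only on $y^1$ and $X$ is affine in $t$.

The next lemma shows that tangential regularity implies everything else that we need. Its proof is a multi-dimensional form of John's decomposition into waves \cite{Jo}.

\begin{lemma}[\textbf{Regularity and structure at the singular time}]\label{L:REG}
The functions $X$ and $U\circ\Phi$ extend to $C^k$ functions on $[0,T_*]\times\R^d$. The function $J(T_*,\cdot)$ has a zero. At each zero, $\nabla_yJ=0$, $J_t<0$, and
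\begin{equation}\label{E:SIMPLE}
\partial_1U=\alpha r\quad\text{with}\quad\alpha<0,\qquad r:=\big(\sqrt{\gamma p\varrho},\,n/|n|,\,0\big).
\end{equation}
\end{lemma}

\begin{proof}
Write the equations for $U$ in the usual symmetric form $\A^0\partial_tU+\A^i\partial_{x^i}U=0$, with $\A^0>0$. Write the eikonal equation as $X_t=\lambda(U,\xi)$, where $\xi_a=X_a$. In the geometric coordinates,
\[
JY+B\,\partial_1U=0,\qquad Y:=\A^0U_t+\A^aU_a,\qquad B:=\A^1-\xi_a\A^a-\lambda\A^0 .
\]
The symmetric matrix $B(U,\xi)$ has a one-dimensional kernel, spanned by $r(U,\xi)$. Hence
\begin{equation}\label{E:DECOMP}
r\cdot Y=0,\qquad\partial_1U=\alpha r+J\zeta
\end{equation}
for a scalar function $\alpha$, where $\zeta\perp r$ solves $B\zeta=-Y$. The vector $\zeta$ is a smooth function of $U$, $\xi$, $U_t$ and $U_a$.

Let $L:=\partial_t-\lambda_{\xi_a}\partial_a$. Applying $\partial_1$ to the eikonal equation gives
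\begin{equation}\label{E:LJ}
LJ=\tfrac{\gamma+1}{2}|n|\,\alpha+(\lambda_U\cdot\zeta)J .
\end{equation}
Differentiating $Br=0$ in $\xi_a$ gives $Br_{\xi_a}=(\A^a+\lambda_{\xi_a}\A^0)r$, and therefore
\[
r\cdot\A^ar=-\lambda_{\xi_a}r\cdot\A^0r,\qquad r_{\xi_a}\cdot Y=-\zeta\cdot(\A^a+\lambda_{\xi_a}\A^0)r .
\]
Now apply $\partial_1$ to $r\cdot Y=0$, using \eqref{E:DECOMP} and $\partial_1\xi_a=J_a$. By the last two identities, the terms containing derivatives of $\alpha$ or $J$ add up to $(r\cdot\A^0r)L\alpha+(r\cdot\A^0\zeta)LJ$. The other terms are linear in $(\alpha,J)$. Together with \eqref{E:LJ}, this yields
\begin{equation}\label{E:ODE}
L(\alpha,J)=\mathsf{C}\,(\alpha,J),
\end{equation}
where the matrix $\mathsf C$ is a smooth function of the tangential derivatives of $(U,X)$ of order at most two.

Give $\partial_1$ weight two and each tangential derivative weight one. We show by induction on $i$ that the derivatives of $(U,X-y^1)$ of weight at most $N$, with at most $i$ factors $\partial_1$, are bounded. The case $i=0$ is the hypothesis. Assume the claim for $i$, and call a derivative \emph{allowed} if it has weight at most $N-2$ and at most $i$ factors $\partial_1$. The allowed derivatives of $\mathsf C$, $r$, $\zeta$ and $\lambda_{\xi_a}$ are bounded. Commuting \eqref{E:ODE} with the allowed spatial derivatives gives a closed linear system along $L$ with bounded coefficients. By Gronwall's inequality, these derivatives of $(\alpha,J)$ are bounded, and \eqref{E:ODE} then bounds the allowed derivatives that involve $\partial_t$. By \eqref{E:DECOMP} and $\partial_1X=J$, the claim holds for $i+1$. In particular, all derivatives of order at most $k+1$ are bounded, which gives the $C^k$ extension.

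If $J(T_*,\cdot)$ had no zero, then $\nabla_xU$ would be bounded. A zero is a minimum, so $\nabla_yJ=0$ there, and also $J_t\leq0$. Since \eqref{E:ODE} is linear and $J>0$ initially, $(\alpha,J)$ never vanishes. Thus $\alpha\neq0$ at a zero of $J$, and \eqref{E:LJ} shows that $J_t$ and $\alpha$ are both negative there.
\end{proof}

\section{Precise statement of the main results}\label{S:RESULTS}

\begin{theorem}[\textbf{Continuation and branching at the first shock}]\label{T:MAIN}
Let $d\geq2$ and $1<\gamma\leq1+2/d$. There is $\eta_0=\eta_0(d,\gamma)>0$ with the following property. Suppose that the smooth solution with data $(\varrho_0,v_0,s_0)$ has a shock singularity of strength at most $\eta_0$ at time $T_*$, and let $\epsilon>0$.
\begin{enumerate}
\item[\textbf{i)}] Every entropy solution with these data equals the smooth solution for $t<T_*$.
\item[\textbf{ii)}] There are infinitely many entropy solutions on $[0,\infty)\times\T$ with these data such that any two differ on a subset of positive measure of $(T_*,T_*+\tau)\times\T$, for every $\tau>0$.
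\item[\textbf{iii)}] For each of the solutions in \textbf{ii)}, $\varrho$ and $\varrho^{-1}$ are bounded on $[0,\infty)\times\T$,
\[
\min s_0-\epsilon\leq s\leq\max s_0+\epsilon,
\]
and $v$ is bounded on compact subsets of $(T_*,\infty)\times\T$. The total entropy is strictly increasing after $T_*$.
\end{enumerate}
If $s_0$ is constant, there is also a family as in \textbf{ii)}, with the same bounds, for which $s\equiv s_0$. Its members solve the isentropic Euler equations and conserve energy locally.
\end{theorem}

\begin{theorem}[\textbf{An open set of smooth data}]\label{T:OPEN}
Let $d=3$ and $1<\gamma\leq5/3$. Take a non-constant, smooth, simple isentropic plane wave on $\R\times(\R/\mathbb Z)^2$ that equals a constant state at rest outside a slab and has sufficiently small amplitude. For $L_1$ large, regard its initial data as data on $\T=(\R/L_1\mathbb Z)\times(\R/\mathbb Z)^2$. Then the hypotheses and conclusions of Theorem~\ref{T:MAIN} hold for all data in a neighborhood of these in $C^\infty(\T)$.
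\end{theorem}

\begin{remark}[\textbf{What is not proved}]\label{R:LIMITS}
Our continuations are not piecewise smooth, so we do not solve the shock development problem in the form posed in \cite{Ch2}. The construction spreads a small amount of energy over the whole torus immediately after $T_*$. For this reason, the velocity is controlled only in $L^3$ near $t=T_*$, and we do not obtain non-uniqueness among bounded solutions, as \cite{CDK,CKMS} do for their special data. For non-constant $s_0$, we obtain the minimum principle for $s$ only up to the arbitrarily small error $\epsilon$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{T:OPEN}]
We use the following result of Luk--Speck; see \cite[Theorem~1.1]{LS} and the precise version and pointwise estimates given in that paper. Normalize the constant state to have $s=0$ and unit sound speed, and let the wave move to the right. Let its amplitude $\mathring\alpha$ be small, depending only on the equation of state and the constant state. Fix a slab containing its initial support and an integer $N$. Then every smooth perturbation of the data that is supported in the slab, and is small enough in a high Sobolev norm, gives a solution on $[0,T_*)\times\R\times(\R/\mathbb Z)^2$ with these properties:
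\begin{itemize}
\item $T_*$ is close to the blowup time $T_0$ of the plane wave, the gradient is unbounded, and the solution stays within $O(\mathring\alpha)$ of the constant state;
\item if $u$ is the eikonal function whose level sets are initially the planes $x^1=\mathrm{const}$, then $(t,u,x^2,x^3)$ are coordinates, and the null generator of the level sets, normalized to have time component one, stays within $O(\mathring\alpha)$ of $\partial_t+\partial_{x^1}$;
\item the derivatives tangent to the level sets, up to order $N$, of the fluid variables and of the Cartesian components of this generator are bounded.
\end{itemize}
The generator has spatial part $v+\sqrt{\gamma p/\varrho}\,n/|n|$. Hence $X_a$ and $X_t$ are smooth functions of the quantities in the last item, and conditions (1) and (2) of Definition~\ref{D:SHOCK} hold. The strength is $O(\mathring\alpha)$, so it is at most $\eta_0$ if $\mathring\alpha$ is small.

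It remains to pass to the torus. Choose $L_1$ so that the wave is initially supported in $|x^1|\leq L_1/8$ and signals travel less than $L_1/8$ in time $2T_0$. Given a small periodic perturbation, lift it, multiply it by a cutoff equal to one for $|x^1|\leq L_1$, and add it to the single wave. The result above applies to these data, which agree with the periodic data for $|x^1|\leq7L_1/8$. By finite speed of propagation, the solution and its eikonal function on $|x^1|\leq5L_1/8$ are those of the periodic problem. For $|x^1|\geq L_1/4$, the solution is a small smooth perturbation of the constant state. Thus the blowup takes place within the region that we retain.
\end{proof}

\section{Overview of the proof of Theorem~\ref{T:MAIN}}\label{S:OVERVIEW}

\begin{enumerate}
\item \textbf{(Folding).} As in Alinhac's picture of blowup \cite{Al}, the solution is a regular function of $(t,y)$ and only the map $\Phi$ degenerates. We extend both past $T_*$, with small errors. Then $\Phi$ folds and the solution becomes multivalued. We replace it by the alternating sum of its sheets.

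For scalar conservation laws, this is Brenier's averaging of multivalued solutions \cite{Br}. For Burgers' equation with three sheets, $u=u_1-u_2+u_3$ solves
\[
\partial_tu+\partial_x\big(u^2/2+R\big)=0,\qquad R=(u_2-u_1)(u_3-u_2)\geq0 .
\]
The sign of $R$ is an instance of Szeg\H{o}'s inequality \cite{Sz}. Our main observation is that, for the Euler equations, the corresponding defect is a positive definite matrix. This holds for any number of sheets, which is why we need no non-degeneracy.

\item \textbf{(Releasing energy).} Positivity leaves room for a small perturbation inside the fold. We choose it, through a virial identity, so that the total energy drops by a fixed power of $t-T_*$. This pays for the errors of the extension, which are of higher order.

\item \textbf{(Continuation and smoothing).} We continue for all time by a measure-valued flow of the kind studied in \cite{BFH}, and we spend part of the released energy on smoothing it. Passing from measure-valued flows to smooth subsolutions follows \cite{SW,CVY}, and the range $\gamma\leq1+2/d$ appears in \cite{CVY} for the same reason as here. Our smoothing must switch on at $T_*$ without changing the past, and it must keep the energy flux integrable.

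\item \textbf{(Convex integration).} We turn the subsolution into solutions by the method of De Lellis--Sz\'ekelyhidi \cite{DS1,DS2}. The density oscillates at fixed pressure, much as in \cite{GKS}, and the energy flux is one of the unknowns, as in \cite{Ma,BM}.
\end{enumerate}

\section{Proof of Theorem~\ref{T:MAIN}}\label{S:PROOF}

\subsection{Uniqueness before the shock}
Part \textbf{i)} is the relative energy argument of Dafermos \cite{Da}. Denote the smooth solution by tildes, and set $\tilde\vartheta:=\tilde p/((\gamma-1)\tilde\varrho)$ and
\[
e:=\frac p{\gamma-1}-\tilde\vartheta\varrho(\gamma+s-\tilde s)+\tilde p .
\]
This is the Taylor remainder of the strictly convex function $(\varrho,S)\mapsto p/(\gamma-1)$. Under the bounds of Definition~\ref{D:ENTROPY}, it is comparable to $|\varrho-\tilde\varrho|^2+|s-\tilde s|^2$. Test the four relations \eqref{E:EULER} with $\frac12|\tilde v|^2-\tilde\vartheta(\gamma-\tilde s)$, $-\tilde v$, $1$ and $-\tilde\vartheta$, respectively. With $w:=v-\tilde v$, we obtain for a.e.\ $t<T_*$
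\[
\int_\T\Big(\frac12\varrho|w|^2+e\Big)(t)\leq-\int_0^t\!\!\int_\T\Big\{\varrho\,w\otimes w:\nabla\tilde v+(\gamma-1)e\Div\tilde v+\varrho(s-\tilde s)\,w\cdot\nabla\tilde\vartheta\Big\}.
\]
Gronwall's inequality shows that the left-hand side vanishes.

\subsection{Relaxed flows}
From now on, we \emph{translate time so that $T_*=0$}. After a Galilean boost, we assume that the total momentum is zero. Let $\En$ be the total energy of the smooth solution. Let $I$ and $I'$ be the closed neighborhoods of $[\min s_0,\max s_0]$ of radii $\epsilon/2$ and $\epsilon$.

For a measure $f$ in the variables $(x,w,\sigma)\in\T\times\R^d\times I$, we write $\mom{g}$ for the measure on $\T$ obtained by integrating $g(w,\sigma)$ against $f$. The variable $w$ is a velocity and $\sigma$ is an entropy.

\begin{definition}[\textbf{Relaxed flow}]\label{D:RELAXED}
A relaxed flow is a pair $(f,\Sigma)$, weakly measurable in time, where $f$ is a finite nonnegative measure as above and $\Sigma$ is a symmetric matrix of finite measures on $\T$. We set
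\begin{gather*}
\varrho:=\mom1,\quad m:=\mom w,\quad S:=\mom\sigma,\quad Q:=\mom{\sigma w},\\
Z:=\mom{e^{\sigma/\gamma}},\qquad P:=Z^\gamma .
\end{gather*}
We require that $Z\in L^\gamma(\T)$, that
\begin{gather}
\partial_t\varrho+\Div m=0,\qquad\partial_tm+\Div\Sigma=0,\qquad\partial_tS+\Div Q=0,\label{E:RELEQ}\\
\Sigma\geq\mom{w\otimes w}+P\,\Id,\label{E:RELINEQ}
\end{gather}
and that the \emph{energy} $\HH(t):=\int_\T(\frac12\tr\Sigma+\kappa P)$ be bounded.
\end{definition}

The quantity $P$ is the common pressure of a mixture whose components have entropies distributed according to $f$. It is convex in $f$, and $\kappa\geq0$. Hence averaging preserves \eqref{E:RELINEQ}, and the energy of an average is at most the average of the energies.

\begin{lemma}[\textbf{Global relaxed flows}]\label{L:GALERKIN}
Let $W_1$ be a bounded measurable state with density bounded below and entropy in $I$. There is a relaxed flow, defined for all later times, that has initial data $W_1$ in the weak sense and satisfies $\HH\leq\int_\T E(W_1)$.
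\end{lemma}

\begin{proof}
Let $Y_l$ be the space of vector-valued trigonometric polynomials of degree at most $l$. Take as data the Fej\'er means of order $l$ of $\varrho_1,v_1,s_1$. We seek $v(t)\in Y_l$ such that $\varrho$ and $s$ solve the continuity and transport equations with velocity $v$, and
\[
\frac d{dt}\int_\T(\varrho+l^{-1})\,v\cdot\phi=\int_\T\Pi(W):\nabla\phi\qquad\text{for all }\phi\in Y_l .
\]
Given $v$, we find $(\varrho,s)$ by characteristics, and the time-integrated equation defines a new velocity. On a short time interval, this map is a contraction. Taking $\phi=v$ shows that $\int_\T(E+\frac1{2l}|v|^2)$ is constant. This bounds $v$ in the finite-dimensional space $Y_l$, so the solution $(\varrho_l,v_l,s_l)$ is global. Also $s_l\in I$, and $l^{-1}v_l\to0$ in $L^\infty_tL^2_x$.

Pass to weak limits along a subsequence:
\[
\varrho_l\,\delta_{(v_l,s_l)}\rightharpoonup f,\qquad\varrho_lv_l\otimes v_l\rightharpoonup M_\infty,\qquad p_l\rightharpoonup p_\infty .
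\]
The second moments in $w$ are bounded, so the moments of order at most one converge, and $M_\infty\geq\mom{w\otimes w}$. Since $p_l^{1/\gamma}=\varrho_le^{s_l/\gamma}\rightharpoonup Z$, convexity gives $p_\infty\geq P$. Thus $\Sigma:=M_\infty+p_\infty\Id$ satisfies \eqref{E:RELEQ} and \eqref{E:RELINEQ}. The energy bound follows from \eqref{E:KAPPA}.
\end{proof}

Next, we associate a measure to a state $W$ and a prescribed entropy flux $Q$. Set
\[
j:=Q-q(W),\qquad\beta:=\Big(\frac{|j|}{\sqrt{\varrho p}}\Big)^{1/2},\qquad\omega:=\frac{j}{\varrho\beta},
\]
with $\omega=0$ if $j=0$, and
\[
f[W,Q]:=\frac\varrho2\big(\delta_{(v+\omega,\,s+\beta)}+\delta_{(v-\omega,\,s-\beta)}\big).
\]
Its moments of $1,w,\sigma,\sigma w$ are $\varrho,m,S,Q$. For this measure, $P$ and the right-hand side of \eqref{E:RELINEQ} are
\begin{equation}\label{E:PN}
\begin{split}
P[W,Q]&=p\cosh^\gamma(\beta/\gamma),\\
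\Lambda[W,Q]&=\frac{m\otimes m}\varrho+\sqrt{\frac p\varrho}\,\frac{j\otimes j}{|j|}+P[W,Q]\,\Id .
\end{split}
\end{equation}
Both are locally Lipschitz in $(W,Q)$. They reduce to $p(W)$ and $\Pi(W)$ when $j=0$.

\subsection{Folding the solution}\label{SS:FOLD}
In this subsection, $W$ denotes the solution as a function of $(t,y)$. Using Lemma~\ref{L:REG}, extend $X$ and $W$ to small positive times as $C^k$ functions, keeping their periodicity.

By Sard's theorem, for each $t$ and a.e.\ $x$, the equation $X(t,\cdot,x')=x^1$ has finitely many real solutions $y_1<\dots<y_{2\nu+1}$, and $J$ has sign $(-1)^{i+1}$ at $y_i$. For a periodic function $G(t,y)$, define the \emph{alternating sum}
\[
\overline G(t,x):=\sum_{i=1}^{2\nu+1}(-1)^{i+1}G(t,y_i,x').
\]
For $t\leq0$, this is just $G$ expressed in Cartesian coordinates. Grouping consecutive terms gives
\begin{equation}\label{E:SUP}
|\overline G|\leq|G(t,y_1,x')|+\int_{y_1}^{y_{2\nu+1}}|\partial_1G|\,dy^1\leq C\|G(t)\|_{C^1}.
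\end{equation}
The area formula gives $\int_\T\overline G\phi\,dx=\int_\T G\,(\phi\circ\Phi)\,J\,dy$. For a density $G$ and a flux $H$, set
\begin{align*}
\D(G,H)&:=\partial_t(JG)+\partial_1(H^1-GX_t-H^aX_a)+\partial_a(JH^a)\\
&\phantom{:}=J(\partial_tG+\partial_aH^a)+\partial_1H^1-X_t\partial_1G-X_a\partial_1H^a .
\end{align*}
The chain rule and an integration by parts show that, for test functions $\phi$,
\begin{equation}\label{E:PUSH}
\iint\big(\overline G\,\partial_t\phi+\overline H\cdot\nabla\phi\big)\,dx\,dt=-\iint\D(G,H)\,(\phi\circ\Phi)\,dy\,dt .
\end{equation}

Call a function $g$ on $[0,t_0]\times\T$ \emph{tame} if it is bounded and
\[
\|g(t,\cdot+z)-g(t',\cdot)\|_{L^1(\T)}\leq C(|t-t'|+|z|).
\]
By \eqref{E:SUP} and \eqref{E:PUSH}, $\overline G$ is tame whenever $G\in C^1$. Lipschitz functions of tame functions are tame.

We first remove the errors of the extension. Let $\FF_i$ be the class of periodic $C^i$ functions of $(t,y)$ that vanish for $t\leq0$.

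\begin{lemma}[\textbf{Exact conservation laws in the geometric coordinates}]\label{L:EXACT}
After modifying $W$ by an element of $\FF_{k-2}$, we can find a vector $H_q$ and a symmetric matrix $H_\Pi$, with entries in $\FF_{k-4}$, such that
\begin{equation}\label{E:EXACT}
\D(\varrho,m)=0,\qquad\D(m,\Pi(W)+H_\Pi)=0,\qquad\D(S,q(W)+H_q)=0 .
\end{equation}
Moreover,
\begin{equation}\label{E:SMALL}
\|H_q(t)\|_{C^1}+\|H_\Pi(t)\|_{C^1}+\Big|\int_\T JE(W)\,dy-\En\Big|\leq Ct^{2d+5}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $g\in\FF_i$, with $i\leq k-1$, has mean zero in $y$. We solve $\D(0,H)=g$ with $H\in\FF_i$. Let $g^\flat(t,y')$ be the mean of $g$ in $y^1$, and put $H^a:=\partial_a\Delta_{y'}^{-1}g^\flat$. Then $\D(0,H)=\partial_1H^1+Jg^\flat$. Since $J$ has mean one on each line, we can take for $H^1$ a periodic primitive of $g-Jg^\flat$. Note that the $H^a$ do not depend on $y^1$.

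If $g$ is vector-valued, we can make $H$ a symmetric matrix with entries in $\FF_{i-1}$. To solve the rows $a\geq2$, obtain $(H^{ab})$ by applying $\RR$ in the variable $y'$ to $(g^a)^\flat$, and define $H^{a1}$ as a primitive, as before. Set $H^{1a}:=H^{a1}$, and apply the scalar construction to the remaining error in the first row. This adds to $H^{1a}=H^{a1}$ functions that do not depend on $y^1$, so it does not affect the other rows.

The mean of $\D(G,H)$ is $\frac d{dt}\int_\T JG$, and all three conservation laws hold for $t\leq0$. We now proceed in four steps.
\begin{enumerate}
\item Add functions of $t$ in $\FF_{k-1}$ to $\varrho$ and $S$, so that $\int J\varrho$ and $\int JS$ are constant.
\item Now $\D(\varrho,m)\in\FF_{k-2}$ has mean zero. Correct $m$ so that it vanishes.
\item Add a function of $t$ in $\FF_{k-2}$ to $m$, so that $\int Jm$ is constant. This does not change $\D(\varrho,m)$.
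\item Now $\D(m,\Pi(W))$ and $\D(S,q(W))$ lie in $\FF_{k-3}$ and have mean zero. Solve for $H_\Pi$ and $H_q$.
\end{enumerate}
Finally, $\int JE(W)-\En\in\FF_{k-2}$. Since $k-5=2d+5$, Taylor's theorem gives \eqref{E:SMALL}.
\end{proof}

Write $\overline p$, $\overline\Pi$, $\overline q$ for the alternating sums of $p(W)$, $\Pi(W)$, $q(W)$, and set
\[
D(t,x):=\sum_{i=1}^\nu(y_{2i}-y_{2i-1})(y_{2i+1}-y_{2i})\geq0 .
\]
Fix a zero $y_*$ of $J(0,\cdot)$. Let $B_t$ be the ball of radius $t^2$ about $x_*(t):=\Phi(t,y_*)$. The next lemma is the heart of the proof.

\begin{lemma}[\textbf{Positivity of the defect}]\label{L:DEFECT}
If $\eta_0=\eta_0(d,\gamma)$ is small enough, there is $c>0$ such that the following hold for all small $t>0$ and a.e.\ $x$. The state $\overline W$ lies in a fixed compact subset of $\{\varrho>0\}$. The two entropy values in $f[\overline W,\overline q]$ lie within $\epsilon/4$ of $[\min s_0,\max s_0]$. Moreover,
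\begin{equation}\label{E:DEFECT}
\overline\Pi-\Lambda[\overline W,\overline q]\geq cD\,\Id,\qquad\overline p-P[\overline W,\overline q]\geq cD,
\end{equation}
and $D\geq ct$ on $B_t$.
\end{lemma}

\begin{proof}
If $\nu=0$, both sides of each inequality in \eqref{E:DEFECT} vanish, and the first two assertions follow by continuity. Assume that $\nu\geq1$.

\medskip\noindent\emph{Step 1: Localization.}
Intersect the zero set of $J(0,\cdot)$ with a line parallel to the $y^1$-axis. We call each connected component a \emph{collapsing segment}; it may be a single point. On $[y_1,y_{2\nu+1}]\times\{x'\}$, the function $J(t,\cdot)$ has integral zero and takes a negative value. Hence any limit of such intervals as $t\to0$ lies in a collapsing segment. By compactness, it suffices to treat the case in which $t$ is small and the interval lies in a small neighborhood of one collapsing segment $\Gamma$.

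Along $\Gamma$, we have $\partial_1X_a=J_a=0$, so $n$ is constant. By \eqref{E:SIMPLE}, the state runs along an integral curve of $r$ at nonzero speed. On this curve, $s$ is constant and $\varrho$ is monotone. Since $\Phi(0,\cdot)$ maps $\Gamma$ to a point, $\varrho$ varies on $\Gamma$ by a factor of at most $1+\eta_0$.

The inequalities \eqref{E:DEFECT} keep their form under boosts, rotations and changes of units. We may therefore assume that $n/|n|=e_1$ and that $W=W_0:=(1,0,0)$ at one end of $\Gamma$. In the variables $W$, the vector $r$ at $W_0$ is then a positive multiple of $r_0:=(1,\sqrt\gamma\,e_1,0)$.

Let $\eta>0$. If $\eta_0$ is small, depending only on $\eta,d,\gamma$, and the neighborhood of $\Gamma$ is small, then the following hold on $[y_1,y_{2\nu+1}]$:
\begin{itemize}
\item $|W-W_0|$ and the total variation of $W$ are at most $\eta$;
\item $|\partial_1W|$ is bounded below, and $\partial_1W$ lies in the convex cone of vectors that make an angle at most $\eta$ with $-r_0$.
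\end{itemize}

\medskip\noindent\emph{Step 2: A formula for the defect.}
Let $W_i:=W(t,y_i,x')$ and
\[
\mathbf a_i:=\sum_{l=1}^i(W_{2l}-W_{2l-1}),\qquad\mathbf b_i:=W_{2i+1}-W_{2i}.
\]
These vectors lie in the cone, so $\Theta:=\sum_i|\mathbf a_i||\mathbf b_i|\geq cD$. The partial alternating sums $V_i:=W_1-W_2+\dots+W_{2i+1}$ satisfy $V_{i-1}=W_{2i}-\mathbf a_i$ and $V_i=W_{2i}-\mathbf a_i+\mathbf b_i$. Hence, for a $C^2$ function $g$,
\begin{multline*}
g(V_{i-1})-g(W_{2i})+g(W_{2i+1})-g(V_i)\\
=\int_0^1\!\!\int_0^1g''(W_{2i}-\theta_1\mathbf a_i+\theta_2\mathbf b_i)[\mathbf a_i,\mathbf b_i]\,d\theta_1d\theta_2 .
\end{multline*}
The sum of the left-hand sides over $i=1,\dots,\nu$ is $\overline{g(W)}-g(\overline W)$. All the states that occur here, including $\overline W$, lie within $2\eta$ of $W_0$. At $W_0$, we compute that
\[
p''[r_0,r_0]=\gamma(\gamma-1),\qquad\Pi''[r_0,r_0]=2\gamma\,e_1\otimes e_1+\gamma(\gamma-1)\Id,\qquad q''[r_0,r_0]=0 .
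\]
So, for small $\eta$, there are constants $c_0,C_0>0$ depending only on $d,\gamma$ with
\[
\overline p-p(\overline W)\geq c_0\Theta,\qquad\overline\Pi-\Pi(\overline W)\geq c_0\Theta\,\Id,\qquad|\overline q-q(\overline W)|\leq C_0\eta\,\Theta .
\]
The functions \eqref{E:PN} are Lipschitz. Thus \eqref{E:DEFECT} follows once $\eta$ is small, and this choice fixes $\eta_0$.

In our normalization, $S$, $q(W)$ and their $\partial_1$-derivatives vanish on $\Gamma$. By \eqref{E:SUP}, $\overline S$ and $\overline q$ are as small as we wish if the neighborhood of $\Gamma$ is small. This proves the assertion about the entropy values.

\medskip\noindent\emph{Step 3: The lower bound.}
By Lemma~\ref{L:REG}, we have $J\leq-c_1t$ for $|y-y_*|\leq c_1\sqrt t$, with some $c_1>0$ and all small $t$. If $x\in B_t$, then $|X(t,y_*^1,x')-x^1|\leq Ct^2$. Hence one of the $y_i$ lies within $Ct$ of $y_*^1$, and its index is even. Since $X$ is strictly decreasing in $y^1$ on the ball $|y-y_*|\leq c_1\sqrt t$, both $y_{i-1}$ and $y_{i+1}$ are at distance at least $c_1\sqrt t/2$ from $y_i$. Thus $D\geq ct$.
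\end{proof}

We now use the positivity on $B_t$ to release energy. Set
\[
\delta(t):=\Big(\frac t{1+t}\Big)^{2d+4}.
\]

\begin{proposition}[\textbf{A relaxed flow that loses energy at once}]\label{P:FLOW}
There are $t_\sharp,c>0$ and a relaxed flow on $(0,\infty)$, with zero total momentum, such that $\HH\leq\En-c\,\delta$. For $t\leq t_\sharp$, the support of $f$ is uniformly bounded, $\varrho$ is bounded below, and $\varrho,m,S,\Sigma,Z$ are tame. At $t=0$, these functions equal the limits of $\varrho,m,S,\Pi(W),p^{1/\gamma}$ for the smooth solution.
\end{proposition}

\begin{proof}
Take a smooth $\chi\geq0$, not identically zero, supported in the unit ball, and set
\[
\psi(t,x):=-t^6\chi\Big(\frac{x-x_*(t)}{t^2}\Big).
\]
Its second derivatives in $(t,x)$ are $O(t^2)$ and are supported in $B_t$. Its third derivatives are bounded. Also,
\begin{equation}\label{E:VIRIAL}
\int_\T\partial_t^2\psi\,dx=\frac{d^2}{dt^2}\int_\T\psi\,dx=-c_\chi t^{2d+4},\qquad c_\chi>0 .
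\end{equation}
With a constant $C_1$ to be chosen, define
\begin{align*}
W^\sharp&:=\overline W+(\Delta\psi,\,-\nabla\partial_t\psi,\,0),\qquad Q:=\overline q+\overline{H_q},\qquad f:=f[W^\sharp,Q],\\
\Sigma&:=\overline\Pi+\overline{H_\Pi}+\big(\partial_t^2\psi+C_1t^{2d+5}\big)\Id .
\end{align*}
The contributions of $\psi$ to \eqref{E:RELEQ} cancel. So \eqref{E:RELEQ} follows from \eqref{E:PUSH} and \eqref{E:EXACT}.

By \eqref{E:SUP} and \eqref{E:SMALL}, the pair $(W^\sharp,Q)$ differs from $(\overline W,\overline q)$ by $O(t^2\mathbf 1_{B_t}+t^{2d+5})$. Hence Lemma~\ref{L:DEFECT} gives
\begin{align*}
\Sigma-\Lambda[W^\sharp,Q]&\geq\big\{(ct-Ct^2)\mathbf 1_{B_t}+(C_1-C)t^{2d+5}\big\}\Id,\\
\overline p-P[W^\sharp,Q]&\geq(ct-Ct^2)\mathbf 1_{B_t}-Ct^{2d+5},
\end{align*}
with $C$ independent of $C_1$. We take $C_1=C$. Then, for small $t$, inequality \eqref{E:RELINEQ} holds and the entropy values lie in $I$. By \eqref{E:KAPPA}, \eqref{E:SMALL} and \eqref{E:VIRIAL},
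\[
\HH(t)\leq\int_\T JE(W)\,dy-\frac d2c_\chi t^{2d+4}+Ct^{2d+5}\leq\En-c\,t^{2d+4}
\]
on some interval $(0,t_\sharp]$. The assertions about tameness and about $t=0$ follow from the formulas.

The state $W^\sharp(t_\sharp)$ has energy at most $\HH(t_\sharp)$, since $\Pi(W^\sharp)\leq\Sigma$ and $p(W^\sharp)\leq P$. For $t>t_\sharp$, we use the flow that Lemma~\ref{L:GALERKIN} provides for this state. The densities $\varrho,m,S$ match at $t_\sharp$, so \eqref{E:RELEQ} holds across that time.
\end{proof}

\subsection{Smoothing}
We now construct a smooth subsolution. For $p>0$, let $K_p$ be the set of all vectors
\[
(\varrho,m,S,Q,M,F,G)=\Big(\varrho,\ \varrho v,\ \varrho s,\ \varrho sv,\ \varrho v\otimes v,\ \Big(\frac{\varrho|v|^2}2+\frac{\gamma p}{\gamma-1}\Big)v,\ \varrho|v|^3+g\Big)
\]
with $v\in\R^d$, $s\in I'$, $g\geq0$ and $\varrho=p^{1/\gamma}e^{-s/\gamma}$. The component $M$ ranges over symmetric matrices. The last component serves only to control the $L^3$ norm.

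\begin{proposition}[\textbf{A smooth strict subsolution}]\label{P:SUB}
There are smooth functions $p$ and $z=(\varrho,m,S,Q,M,F)$ on $(0,\infty)\times\T$, with $p$ and $p^{-1}$ bounded, that have the following properties.
\begin{enumerate}
\item With $E:=\frac12\tr M+p/(\gamma-1)$ and a function $h(t)$ with $\dot h>0$,
\begin{equation}\label{E:SUB}
\begin{aligned}
\partial_t\varrho+\Div m&=0,&\qquad\partial_tm+\Div M+\nabla p&=0,\\
\partial_tE+\Div F&=0,&\partial_tS+\Div Q&=\tfrac12\dot h\varrho .
\end{aligned}
\end{equation}
\item For $t\leq t_\sharp/2$, the functions $\varrho,m,S,Q,M$ and $\|F(t)\|_{L^1}$ are bounded. As $t\downarrow0$, the densities $\varrho,m,S,E$ converge in $L^1$ to the limits of those of the smooth solution.
\item At each point, $(z,G)$ is an interior point of $\conv K_p$ for all large $G$. For $t\leq t_\sharp/2$, one can take $G=C(1+|F|)$ with a fixed constant $C$.
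\end{enumerate}
\end{proposition}

\begin{proof}
We modify the flow of Proposition~\ref{P:FLOW} in stages.

\medskip\noindent\emph{Step 1: Smoothing in space.}
Let $\ell:=\lambda_1\ell_0$, where $\ell_0$ is smooth and convex, equals $t^{d+3}$ on $[0,1]$, and is affine for $t\geq2$. For $\xi\in\R^d$, let $f^\xi$ be the image of $f$ under $(x,w,\sigma)\mapsto(x+\ell\xi,w+\dot\ell\xi,\sigma)$, and set
\[
\Sigma^\xi:=\big(\Sigma+\dot\ell(m\otimes\xi+\xi\otimes m)+\dot\ell^2\varrho\,\xi\otimes\xi\big)(t,x-\ell\xi).
\]
This is the same flow seen from an accelerated frame. It satisfies \eqref{E:RELEQ} and \eqref{E:RELINEQ}, except that $\partial_tm^\xi+\Div\Sigma^\xi=\ddot\ell\,\xi\varrho^\xi$.

Average over $\xi$ with respect to the standard Gaussian. An integration by parts in $\xi$ shows that the average of $\xi\varrho^\xi$ is $-\ell\nabla\varrho'$, where $\varrho'$ is the average of $\varrho^\xi$. The force is therefore that of a nonnegative pressure. After adding $\ell\ddot\ell\varrho'\Id$ to the averaged stress, we have a relaxed flow again. Its energy exceeds the old one by at most $\frac d2(\dot\ell^2+\ell\ddot\ell)\int_\T\varrho\leq C\lambda_1^2\delta$. Fix $\lambda_1$ small, so that still $\HH\leq\En-c\,\delta$ with a smaller $c$.

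The new $\Sigma$ and the new moments of order at most two in $w$ are smooth in $x$, locally uniformly in $t>0$. Moreover, $m$, $P$ and $P^{-1}$ are bounded on $(0,\infty)\times\T$. For $t\leq t_\sharp$, this follows from Proposition~\ref{P:FLOW}. For $t\geq t_\sharp$, it follows from the energy bound, since the periodized Gaussians of width $\ell\geq\ell(t_\sharp)$ are bounded above and below and $\dot\ell$ is bounded.

\medskip\noindent\emph{Step 2: Smoothing in time.}
Let $\tau:=\lambda_2\tau_0$, where $\tau_0$ is smooth and positive for $t>0$, equals $t^{2d+6}$ on $[0,1]$, and is constant for $t\geq2$. For small $\lambda_2$, we have $\tau\leq t/2$ and $|\dot\tau|+|\ddot\tau|\leq C\lambda_2\delta$. For $|\theta|<1$, put $\phi(t):=t+\theta\tau(t)$. Let $f^\theta(t)$ be the image of $f(\phi(t))$ under $w\mapsto\dot\phi w$, and set
\[
\Sigma^\theta(t):=\dot\phi^2\,\Sigma(\phi(t))-\ddot\phi\,\RR m(\phi(t)).
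\]
Here we use that $m$ has mean zero. The pair $(f^\theta,\Sigma^\theta)$ satisfies \eqref{E:RELEQ}. Average it in $\theta$ against a smooth probability density with compact support in $(-1,1)$. The resulting stress and moments are smooth on $(0,\infty)\times\T$.

\medskip\noindent\emph{Step 3: Entropy production and energy balance.}
Let $h:=\lambda_2\delta$, with $\lambda_2\leq\epsilon/2$. Add to $\sigma$ an independent variable that is uniformly distributed in $[0,h(t)]$. The entropy values now lie in $I'$. This adds $h\varrho/2$ to $S$ and $hm/2$ to $Q$, and it multiplies $P$ by a function of time of size $1+O(h)$. It yields the last equation in \eqref{E:SUB}.

Since $m$ and $P$ are bounded and $\delta(t/2)\geq2^{-2d-4}\delta(t)$, the outcome of Steps 2 and 3 satisfies
\[
\Sigma\geq\mom{w\otimes w}+(P-C\lambda_2\delta)\Id,\qquad\HH\leq\En-(c-C\lambda_2)\delta,
\]
with $c,C>0$ independent of $\lambda_2$. Define
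\[
p:=P,\qquad M:=\Sigma-P\,\Id+\frac2d(\En-\HH)\Id .
\]
For small $\lambda_2$, the matrix $R:=M-\mom{w\otimes w}$ is positive definite. By \eqref{E:KAPPA},
\[
E=\tfrac12\tr\Sigma+\kappa P+\En-\HH .
\]
Its integral is the constant $\En$, so we may set $F:=-\nabla\Delta^{-1}\partial_tE$. This proves (1).

On $[0,t_\sharp/2]$, Steps 1--3 involve only the flow at times before $t_\sharp$. They are built from translations, uniformly Lipschitz changes of time, multiplication by Lipschitz functions of $t$, the operator $\RR$, and averaging. All constants grow at most polynomially in $\xi$. These operations preserve tameness, and together they reduce to the identity at $t=0$. Thus $\varrho,m,S,E$ are tame and have the right values at $t=0$. In particular, $\|F(t)\|_{L^1}\leq C\|\partial_tE(t)\|_{L^1}\leq C$, which proves (2). On the same interval, $\mom{|w|^3}$ is bounded.

\medskip\noindent\emph{Step 4: The interior property.}
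Fix $(t,x)$ and consider the measure in $(w,\sigma)$ that Step 2 produces at this point. The mean of an integrable vector-valued function lies in the convex hull of its range. We may therefore replace the measure by one with finite support and the same moments of $1$, $w$, $\sigma$, $\sigma w$, $w\otimes w$ and $e^{\sigma/\gamma}$. When $t\leq t_\sharp/2$, we also preserve the moment of $|w|^3$. Then we add the independent variable of Step 3 to $\sigma$.

Next, we add to $w$ two further independent variables $w'$ and $w''$ of mean zero. The first is uniform on a ball of radius at most one, so small that its covariance is less than $R/\varrho$. The second supplies the remaining covariance $\Gamma'>0$, and has $\mathbb E|w''|^2w''=\mu$ for a vector $\mu$ at our disposal.

To construct $w''$, choose one of the $d$ principal axes of $\Gamma'$ with equal probabilities, and use a variable on that axis with two values. A variable of mean zero with values $-a_1<0<a_2$ has variance $a_1a_2$ and third moment $a_1a_2(a_2-a_1)$. So a positive variance and an arbitrary third moment can be prescribed. Its third absolute moment is at most $a_1a_2\max(a_1,a_2)$. It follows that $\mathbb E|w''|^3\leq C(|\mu|+|\Gamma'|^{3/2})$.

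The resulting measure $\hat f$ has moments $\varrho,m,S,Q,M$ and $Z=p^{1/\gamma}$. Its moment of
\[
\Big(\frac12|w|^2+\frac\gamma{\gamma-1}Z^{\gamma-1}e^{\sigma/\gamma}\Big)w
\]
equals $\varrho\mu/2$ plus terms independent of $\mu$. We choose $\mu$ so that this moment is $F$. If $t\leq t_\sharp/2$, the other terms are bounded, and hence $\int|w|^3d\hat f\leq C(1+|F|)$.

Now $Z^{-1}e^{\sigma/\gamma}\hat f$ is a probability measure. With respect to it, the mean of the points of $K_p$ with $(v,s,g)=(w,\sigma,0)$ is $(z,\int|w|^3d\hat f)$. Let $G>\int|w|^3d\hat f$. Then $(z,G)\in\conv K_p$.

Suppose that this point lies on a supporting hyperplane. Since $g\geq0$ is free and the inequality for $G$ is strict, the equation of the hyperplane does not involve $G$. It must hold at all the points that we averaged, and the support of $\hat f$ has nonempty interior. We obtain a nontrivial linear relation, on an open set, among $e^{\sigma/\gamma}$, $1$, $w^i$, $\sigma$, $\sigma w^i$, $w^iw^l$ with $i\leq l$, and the components of the last display. These functions are linearly independent, so (3) follows.
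\end{proof}

\subsection{Convex integration}
In this subsection, $z$ includes the component $G$. Let $\mathcal A(\partial)z=0$ denote the linear system
\begin{equation}\label{E:LINEAR}
\begin{aligned}
\partial_t\varrho+\Div m&=0,&\qquad\partial_tm+\Div M&=0,\\
\tfrac12\partial_t\tr M+\Div F&=0,&\partial_tS+\Div Q&=0 .
\end{aligned}
\end{equation}

\begin{proposition}[\textbf{Convex integration on a slab}]\label{P:CI}
Let $\Omega=(t_1,t_2)\times\T$. Let $p>0$ and $z$ be continuous on $\overline\Omega$, and assume that $z$ is everywhere an interior point of $\conv K_p$. Then there are bounded functions $\zeta$, vanishing outside $\Omega$, such that
\[
\mathcal A(\partial)\zeta=0\ \text{ on }\R\times\T,\qquad\int_\Omega\zeta=0,\qquad z+\zeta\in K_p\ \text{ a.e.\ in }\Omega .
\]
They give infinitely many different triples $(\varrho,v,s)$.
\end{proposition}

\begin{proof}
Let $K_p^V$ be the compact subset of $K_p$ on which $|v|,g\leq V$. An interior point of $\conv K_p^V$ is interior to a polytope with vertices in $K_p^V$, and these vertices move continuously with $p$. Hence
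\[
\mathcal U:=\{(p,z):z\in\operatorname{int}\conv K_p^V\}
\]
is open. By compactness, $(p,z)$ takes values in $\mathcal U$ if $V$ is large.

\medskip\noindent\emph{Localized waves.}
Let $\bar z$ be a multiple of the difference of two points of $K_p$, with velocities $v_1$ and $v_2$. Since $d\geq2$, there is $\xi\neq0$ with $\xi\cdot v_1=\xi\cdot v_2$. Put $\Xi_0:=(-\xi\cdot v_1,\xi)$. The symbol $\mathcal A(\Xi_0)$ takes the same value on both points: its energy component is $\gamma p\,\xi\cdot v_1/(\gamma-1)$, and its other components vanish. Thus $\mathcal A(\Xi_0)\bar z=0$.

The symbol is surjective at $\Xi_0$, as one sees by choosing $m$, $M$, $F$, $Q$ in turn. Following Rai\c{t}\u{a} \cite{Ra}, define
\[
\mathcal P(\Xi):=\frac{\big\{\det(\mathcal A\mathcal A^T)-\mathcal A^T\operatorname{adj}(\mathcal A\mathcal A^T)\mathcal A\big\}(\Xi)\,\bar z}{\det(\mathcal A\mathcal A^T)(\Xi_0)} .
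\]
This polynomial is homogeneous of degree $2l$, where $l=d+3$. It satisfies $\mathcal A\mathcal P=0$ and $\mathcal P(\Xi_0)=\bar z$. For a cutoff $0\leq\chi\leq1$ supported in a small ball, the function
\begin{equation}\label{E:WAVE}
(-1)^l\lambda^{-2l}\mathcal P(\partial)\big[\chi\cos(\lambda\,\Xi_0\cdot(t,x))\big]=\bar z\,\chi\cos(\lambda\,\Xi_0\cdot(t,x))+O(\lambda^{-1})
\end{equation}
solves \eqref{E:LINEAR} and has mean zero.

\medskip\noindent\emph{The perturbation step.}
Let $\mathcal X_0$ be the set of $\zeta\in C_c^\infty(\Omega)$ of mean zero that solve \eqref{E:LINEAR} and satisfy $(p,z+\zeta)\in\mathcal U$ everywhere. We claim that for each $\zeta\in\mathcal X_0$ there are $\zeta_\lambda\in\mathcal X_0$ with $\zeta_\lambda\rightharpoonup\zeta$ and
\begin{equation}\label{E:GAIN}
\liminf_{\lambda\to\infty}\|\zeta_\lambda-\zeta\|_{L^2}^2\geq c\int_\Omega\dist^2(z+\zeta,K_p^V),
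\end{equation}
where $c>0$ depends only on $d$.

At a given point, use Carath\'eodory's theorem to write $z+\zeta=\sum_i\mu_iz_i$, a convex combination of a bounded number of points $z_i\in K_p^V$. Let $\mu_0$ be the largest weight. For some $i$, the vector $\bar z:=\frac12\mu_i(z_i-z_0)$ has length at least $c\dist(z+\zeta,K_p^V)$. The points $z+\zeta\pm2\bar z$ lie in $\conv K_p^V$, so the segment between $z+\zeta\pm\bar z$ lies in its interior. As $\mathcal U$ is open, we can add the wave \eqref{E:WAVE} on any sufficiently small ball about the point, for large $\lambda$. Vitali's covering theorem gives finitely many disjoint such balls that carry half of the integral in \eqref{E:GAIN}. This proves the claim.

\medskip\noindent\emph{The Baire argument.}
Let $\mathcal X$ be the weak closure of $\mathcal X_0$ in $L^2$. It is convex, bounded in $L^\infty$, and weakly compact and metrizable. The identity map from $\mathcal X$ to $L^2$ with the norm topology is a pointwise limit of continuous maps, namely mollifications. So its points of continuity are dense.

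Let $\zeta$ be one of them. Choose $\zeta_i\in\mathcal X_0$ converging weakly to $\zeta$. Apply the claim to each $\zeta_i$, and select perturbations $\zeta_i'$ that also converge weakly to $\zeta$ and realize half of the lower bound in \eqref{E:GAIN}. Both sequences converge strongly. Hence $z+\zeta\in K_p^V$ a.e.

Finally, discard the component $G$. The image of $\mathcal X$ is convex. It has more than one point, since $M>m\otimes m/\varrho$ for $z$, whereas equality holds on $K_p$. The images of the points of continuity are dense in it, so there are infinitely many of them.
\end{proof}

\subsection{Conclusion of the proof}
Apply Proposition~\ref{P:CI} to the subsolution of Proposition~\ref{P:SUB} on each slab
\[
\Omega_i:=(2^it_\sharp,2^{i+1}t_\sharp)\times\T,\qquad i\in\mathbb Z .
\]
For $i\leq-2$, we take $G=C(1+|F|)$. On each of the other slabs, we take for $G$ a large constant, which is possible by compactness. Denote the perturbations by $\zeta_i$. The function $z+\sum_i\zeta_i$ takes values in $K_p$. It therefore defines $(\varrho,v,s)$ on $(0,\infty)\times\T$, with $\varrho^\gamma e^s=p$ and $s\in I'$. In particular, $\varrho$ and $\varrho^{-1}$ are bounded, and $v$ is bounded on each slab.

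Since each $\zeta_i$ has mean zero,
\[
\int_0^{t_\sharp/2}\!\!\int_\T\varrho|v|^3\leq C\int_0^{t_\sharp/2}\!\!\int_\T(1+|F|)<\infty,
\]
where $F$ is the flux of the subsolution. All the components of a point of $K_p$ are bounded by $C(1+G)$. Hence $\sum_i\zeta_i$ converges in $L^1_{\mathrm{loc}}(\R\times\T)$, and it solves \eqref{E:LINEAR} across $t=0$.

Extend the subsolution by the smooth solution for $t<0$. By part (2) of Proposition~\ref{P:SUB}, its fluxes are integrable and its densities have no jump at $t=0$. So \eqref{E:SUB} holds across $t=0$, with $h=0$ for $t<0$. Adding $\sum_i\zeta_i$ and using the definition of $K_p$, we obtain \eqref{E:EULER}. The entropy production is the right-hand side of the last equation in \eqref{E:SUB}, which is positive for $t>0$. Thus we have a global entropy solution that satisfies \textbf{iii)}.

On each slab, enumerate infinitely many choices with different $(\varrho,v,s)$. For $l=1,2,\dots$, use the $l$-th choice on every slab. Any two of the resulting solutions differ on every slab, which proves \textbf{ii)}.

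Suppose finally that $s_0$ is constant. After a change of units, $s_0=0$. We extend $S$ by zero in Subsect.~\ref{SS:FOLD}, so that $Q=0$ and all measures are supported in $\{\sigma=0\}$. We take $h=0$ and omit the components $S$ and $Q$. The set $K_p$ then lies in the affine space $\{\varrho=p^{1/\gamma}\}$. We take interiors relative to that space and use perturbations whose $\varrho$-component vanishes. The remaining $d+2$ equations in \eqref{E:LINEAR} still have a surjective symbol on these perturbations. The proof is otherwise unchanged, and it yields solutions with $s\equiv0$. \qed

\end{document}
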